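\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\oMv}{\textsf{OMv}}
\newcommand{\cA}{\mathcal{A}}

\title{Making the Polynomial Method Online and Beating Hashing for
Near Neighbor Search via Thin Matrix-Vector Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $N$ low-degree polynomials are known in advance, and that all of
them must be evaluated at each of a sequence of Boolean points. This is online
matrix-vector multiplication with a thin matrix of coefficients. If many points
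are given together, fast rectangular matrix multiplication solves the problem
in time nearly linear in the output. The fastest offline algorithms for partial
match and for approximate near neighbors rest on this fact, and the known data
structures for both problems are much slower.

We show that preprocessing can take the place of the batch. The key is that any
sufficiently tall matrix with $N$ rows can be encoded so that its product with
any Boolean vector is determined by $(1+\eta)N$ stored numbers. We obtain data
structures of size $N^{1+\delta}$, for any fixed $\delta>0$, with the following
query times, up to factors polynomial in the dimension. Partial match in
dimension $c\log N$ takes time $N^{1-1/\polylog c}$, where the previous exponent
was $1-1/\tilde O(c)$. Finding a $(1+\eps)$-approximate near neighbor in Hamming
space takes time $N^{1-\eps^{2/3}/\polylog(1/\eps)}$ on worst-case inputs. For
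small constant $\eps$ this is polynomially faster than the bound
$N^{1-\Theta(\eps)}$, which is optimal for locality-sensitive hashing, including
data-dependent hashing. On the random instances from which the hashing lower
bounds are derived, the query time is $N^{1-1/\polylog(1/\eps)}$.
\end{abstract}

\section{Introduction}

In \emph{Online Matrix-Vector Multiplication} (\oMv) a matrix $M$ is fixed,
Boolean vectors $v$ arrive one at a time, and each product $Mv$ is due before
the next vector is shown. Henzinger, Krinninger, Nanongkai and
Saranurak~\cite{HKNS15} conjectured that for an $n\times n$ Boolean matrix no
algorithm saves a polynomial factor over $n^2$ time per vector. From this they
derived lower bounds for a long list of dynamic problems. Their reason for the
conjecture is a general one: fast matrix multiplication combines many vectors,
and an online algorithm has only one. Williams~\cite{Wil07} saved a factor
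$\log^2 n$ by table lookup. Larsen and Williams~\cite{LW17} later saved
$2^{\Omega(\sqrt{\log n})}$, amortized, in the Boolean semiring.

The same gap between offline and online appears in high-dimensional search. The
\emph{polynomial method}~\cite{AWY15,AW15,ACW16} splits the database into groups
and represents each group by a low-degree polynomial in the query. It then
evaluates all polynomials on all queries with one rectangular matrix product,
which takes nearly constant time per value~\cite{Cop82}. For a single query this
step is an instance of \oMv{} with a thin matrix, and reading that matrix is
slower than scanning the database.

We show that the matrix need not be read. Throughout, $K$ denotes a sufficiently
large absolute constant.

\begin{theorem}[Thin matrices]\label{thm:thin}
Let $\lambda\ge2$, $0<\eta\le1$, $L=\log(4\lambda/\eta)$ and $N\ge2^{L^K}$. An
integer $N\times\lambda$ matrix $M$ can be encoded in a table of
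$N2^{L^K/\eta}$ integer linear combinations of its entries with the following
property. For every $v\in\{0,1\}^\lambda$, the vector $Mv$ is an integer linear
function of at most $(1+\eta)N$ table entries. The positions read and the
function applied do not depend on $M$.
\end{theorem}

The number of entries read is optimal up to the factor $1+\eta$, because $Mv$
consists of $N$ independent numbers. Theorem~\ref{thm:thin} counts only accesses
to the table. For the vectors that arise in the polynomial method, its tensor
powers also give a fast algorithm.

\begin{theorem}[Online evaluation of polynomials]\label{thm:poly}
Let $1\le t\le d$, $0<\eta\le1$, $L=\log(4d/(\eta t))$ and $N\ge2^{tL^K}$. Let
$F_1,\dots,F_N$ be multilinear polynomials of degree at most $t$ in $d$
variables, with $B$-bit integer coefficients. They can be preprocessed in time
$N2^{tL^K/\eta}\poly(B)$ so that, for any $x\in\{0,1\}^d$, all the values
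$F_1(x),\dots,F_N(x)$ are computed in time
\[
N\cdot2^{\eta t+L^K}\poly(t,B).
\]
The algorithm is deterministic and both bounds hold in the worst case.
\end{theorem}

Each polynomial may have more than $(d/t)^t$ monomials, yet its value costs
about $2^{\eta t}$ operations. The parameter $L$ depends on $d$ only through the
ratio $d/t$. This is what yields polynomial savings when $d$ and $t$ are both
proportional to $\log N$.

\subsection{Consequences for Data Structures}

Table~\ref{tab} lists the results. All our data structures use
$N^{1+\delta}\poly(d)$ space and preprocessing time, where $N$ is the number of
points, $d$ is the dimension, and $\delta>0$ is any constant.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Problem & Previous, online & Offline & This paper, online\\
\hline\hline
Partial match, $d=c\log N$ & $1/\tilde O(c)$ & $1/O(\log c)$
  & $1/\polylog c$ (Cor.~\ref{cor:pm})\\
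\hline
$(1+\eps)$-near neighbor & $\Theta(\eps)$ & $\tilde\Omega(\eps^{1/3})$
  & $\tilde\Omega(\eps^{2/3})$ (Cor.~\ref{cor:ann})\\
\hline
Random, correlation $\rho$ & $\Theta(\rho)$ & $\Omega(1)$
  & $1/\polylog(1/\rho)$ (Cor.~\ref{cor:random})\\
\hline
\end{tabular}
\caption{Each entry is an exponent $\gamma$ for which the time per query is
$N^{1-\gamma}\poly(d)$, so larger is better. The offline column assumes that $N$
queries are given at once.}\label{tab}
\end{table}

\paragraph{Partial Match.}
The database consists of $N$ strings in $\{0,1\}^d$. A query is a pattern in
$\{0,1,*\}^d$, and we must return a string that matches it, if there is one. The
problem goes back to Rivest~\cite{Riv76} and is equivalent to online orthogonal
vectors. For $d=c\log N$, the best data structures of near-linear size have
query time $N^{1-1/\tilde O(c)}$~\cite{Cha17,AJW25}; see
also~\cite{CIP02,GGKS26}. That bound gives nothing once $d$ exceeds $\log^2N$.
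Offline, Abboud, Williams and Yu~\cite{AWY15} achieve $N^{1-1/O(\log c)}$ per
query. We obtain $N^{1-1/\polylog c}$ online. In every polylogarithmic dimension
this is $N^{1-1/\poly(\log\log N)}$.

\paragraph{Approximate Near Neighbors.}
The database consists of $N$ points in $\{0,1\}^d$, and a radius $R$ is fixed.
If some point is within Hamming distance $R$ of the query, we must return a
point within distance $(1+\eps)R$. Locality-sensitive hashing~\cite{IM98} has
query time $N^{1-\Theta(\eps)}$ with subquadratic space. Its exponent has been
optimized, and matching lower bounds are known for classical
hashing~\cite{OWZ14}, for data-dependent hashing~\cite{AR16}, and for the whole
time-space trade-off of list-of-points data structures~\cite{ALRW17}. In all
these models, space $N^2$ forces query time $N^{1-O(\eps)}$. Offline, the
barrier was passed by Valiant~\cite{Val15}, and then by Alman, Chan and
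Williams~\cite{ACW16}. We pass it online, with query time
$N^{1-\tilde\Omega(\eps^{2/3})}$ on worst-case inputs. To our knowledge this is
the first data structure that does so.

\paragraph{Random Instances.}
The hashing lower bounds are proved on a simple distribution. The points are
uniformly random, and the query has correlation $\rho$ with one of them, which
corresponds to $\eps=\Theta(\rho)$. Offline, this is the light bulb problem, for
which the saving in the exponent does not depend on $\rho$~\cite{Val15}. Online,
we improve the saving from $\Theta(\rho)$ to $1/\polylog(1/\rho)$.

\subsection{Discussions}

\paragraph{Our results vs.\ the \oMv{} conjecture.}
This paper neither proves nor refutes the conjecture of~\cite{HKNS15}.
Theorem~\ref{thm:thin} allows arbitrary vectors, but it needs quasi-polynomially
more rows than columns and does not bound the decoding time usefully.
Theorem~\ref{thm:poly} bounds the time, but only for vectors of monomials. What
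we show is that the reason offered for the conjecture fails for the matrix
products behind the polynomial method. Our bounds are consistent with the Strong
Exponential Time Hypothesis, under which the savings in the first two rows of
Table~\ref{tab} must tend to zero~\cite{Wil05,Rub18}.

\paragraph{Structured vectors vs.\ hints and structured matrices.}
Alman and Vassilevska Williams~\cite{AV26} recently gave a data structure for
the entries of a thin matrix product, and refuted hinted versions of the \oMv{}
conjecture for thin hints. There, the candidate vectors are listed during
preprocessing. In our setting there are $2^d$ possible queries, far more than
the size of the data structure. Other work restricts the matrix, for example by
its VC-dimension; see~\cite{AASW26}. Our coefficient matrices are arbitrary. We
use no fast matrix multiplication.

\paragraph{The technique and its sources.}
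Table lookup~\cite{ADKF70,Wil07} replaces $k$ accesses by one, at the price of
raising the table size to the power $k$. It therefore cannot be repeated often.
We follow each lookup step with a compression of the table, which uses the fact
that many rows receive the same query. Entries belonging to different rows are
added together, and the unwanted summands are confined to a small set of rows
that is read separately. This principle is that of coded caching~\cite{MN14} and
of zigzag codes~\cite{TWB13}. Coded caching with few rows was previously
obtained from Ruzsa--Szemer\'edi graphs~\cite{STD17}. We need a sharper
trade-off, and get it from Nisan--Wigderson designs~\cite{NW94}.

Compression spreads the accesses over many more output directions, and accesses
in different directions cannot be merged. The new step is to apply the same
compression a second time, \emph{transposed}, which brings the number of
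directions back down. Lookup, compression and transposed compression together
halve the number of accesses, and they can be iterated. The polynomials in
Section~\ref{sec:apps} are those of~\cite{AWY15,ACW16,Val15}, with minor changes.

\subsection{Notation}

Logarithms are to base $2$, and $[m]=\{1,\dots,m\}$. All matrices are integer
matrices. We write $I_Y$ for the identity matrix indexed by a set $Y$, $C[J]$
for the rows of $C$ indexed by $J$, and $\otimes$ for the Kronecker product. The
model is the word RAM, with words long enough to address the memory used. The
notation $\tilde O,\tilde\Omega$ hides polylogarithmic factors in the displayed
parameter. Database points are distinct, so $d\ge\log N$.

\subsection{Organization}

Section~\ref{sec:inter} proves Theorems~\ref{thm:thin} and~\ref{thm:poly}
through an intermediate object that we call a scheme. Section~\ref{sec:apps}
derives the data structures. Section~\ref{sec:open} lists open problems.

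\section{Intermediate Problems}\label{sec:inter}

Write an $n\times\lambda$ matrix $M$ as a vector indexed by
$[\lambda]\times[n]$. Then $M\mapsto Mv$ is the linear map $v^\top\otimes I_n$.

\begin{definition}[Scheme]
A \emph{scheme} for length $\lambda$ with $n$ copies consists of a matrix $C$
with $\lambda n$ columns and, for each $v\in\{0,1\}^\lambda$, a set $J_v$ of rows
of $C$ and a matrix $D_v$ such that
\[
D_v\,C[J_v]=v^\top\otimes I_n .
\]
Its \emph{size} is the number of rows of $C$. Its \emph{cost} is $\max_v|J_v|$.
\end{definition}

\begin{theorem}\label{thm:scheme}
Let $\lambda\ge2$, $0<\eta\le1$ and $L=\log(4\lambda/\eta)$. There is a scheme
for length $\lambda$ with $n\le2^{L^{O(1)}}$ copies, cost at most $(1+\eta)n$,
and size $2^{L^{O(1)}/\eta}$. All matrix entries have $L^{O(1)}$ bits. The matrix
$C$ can be computed in time $2^{L^{O(1)}/\eta}$. Given $v$, the pair $(J_v,D_v)$
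can be computed in time $2^{L^{O(1)}}$.
\end{theorem}

Theorem~\ref{thm:thin} follows by using a scheme with parameter $\eta/3$ on each
batch of $n$ rows. Indeed $n\le\eta N/3$, so the number of entries read is at
most $(1+\eta/3)(N+n)\le(1+\eta)N$. We prove Theorem~\ref{thm:scheme} in the next
three subsections.

\subsection{Compressing a Table of Linear Forms}

Suppose that one of $Q$ linear forms is to be applied to each of many data
vectors. Storing all the answers takes $Q$ numbers per vector. The next lemma
stores only $r$, and answers correctly apart from a $2/r$ fraction of the
vectors.

\begin{lemma}\label{lem:access}
Let $a_1,\dots,a_Q\in\Z^m$ be row vectors, not necessarily distinct, with
$Q\ge2$. Let $r=2^\ell$ with $\ell\ge1$. There are a set $Y$ with
$r\le|Y|\le2^{(2\ell\log Q)^{O(1)}}$, matrices
\[
X:\Z^{[m]\times Y}\to\Z^{Y\times\{0,1\}^\ell},\qquad
Z:\Z^{Y\times\{0,1\}^\ell}\to\Z^Y,
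\]
and sets $H_q\subseteq B_q\subseteq Y$ for $q\in[Q]$, with the following
properties.
\begin{enumerate}
\item[(a)] $|H_q|=|Y|/r$ and $|B_q|\le2|Y|/r$. For uniform $y\in Y$, the events
$y\in H_q$, $q\in[Q]$, are pairwise independent. So are the events $y\in B_q$.
\item[(b)] Let $\Pi_q$ be the coordinate projection onto
$H_q\times\{0,1\}^\ell$, and $P_q$ the one onto $Y\setminus B_q$. Then
\[
P_q\,Z\,\Pi_q\,X\,(I_m\otimes P_q)=a_q\otimes P_q .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\lceil\log Q\rceil$, and let $b$ be a prime with $2\ell w\le b\le4\ell w$.
Choose $Q$ distinct polynomials of degree at most $w$ over $\mathbb F_b$, and let
$\Gamma_1,\dots,\Gamma_Q\subseteq\mathbb F_b^2$ be their graphs. Each has $b$
points, and any two share at most $w<b$ points. Let $Y$ be the additive group
$(\Z/2b\Z)^{[\ell]\times\mathbb F_b^2}$. Define the homomorphism
$\phi_q:Y\to(\Z/2b\Z)^\ell$ by $\phi_q(y)_i=\sum_{p\in\Gamma_q}y_{i,p}$, and put
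\[
H_q=\phi_q^{-1}\big(\{0,\dots,b-1\}^\ell\big),\qquad
B_q=\phi_q^{-1}\big(\{0,\dots,b+w-1\}^\ell\big).
\]
For $q\ne q'$, each of $\Gamma_q,\Gamma_{q'}$ has a point outside the other.
Hence $(\phi_q(y),\phi_{q'}(y))$ is uniform when $y$ is. Since
$(1+w/b)^\ell\le e^{1/2}<2$, this proves (a).

For $l\in\{0,1\}^\ell$, let $s_{q,l}\in Y$ have entry $l_i$ at $(i,p)$ for
$p\in\Gamma_q$, and entry $0$ elsewhere. Then $\phi_q(s_{q,l})=b\cdot l$, whereas
$\phi_q(s_{q',l})\in\{0,\dots,w\}^\ell$ for $q'\ne q$. Therefore:
\begin{enumerate}
\item[(1)] for each $y\in Y$ there is exactly one $l$ with $y-s_{q,l}\in H_q$;
\item[(2)] if $z\in H_q$ and $q'\ne q$, then $z+s_{q',l}\in B_q$ for every $l$.
\end{enumerate}
View the input of $X$ as a function $M:Y\to\Z^m$, and define
\[
(XM)(z,l)=\sum_{q'\in[Q]}a_{q'}M(z+s_{q',l}),\qquad
(ZT)(y)=\sum_{q'\in[Q]}\ \sum_{l\in\{0,1\}^\ell}T(y-s_{q',l},\,l).
\]
To prove (b), let $M$ vanish on $B_q$, let $y\notin B_q$, and let $T=\Pi_qXM$. By
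(2), $y-s_{q',l}\notin H_q$ for $q'\neq q$, so only the terms with $q'=q$
contribute to $(ZT)(y)$. By (1), only one value of $l$ contributes. Thus
$(ZT)(y)=(XM)(z,l)$, where $z=y-s_{q,l}\in H_q$. By (2) again,
$M(z+s_{q',l})=0$ for $q'\ne q$. What remains is $a_qM(z+s_{q,l})=a_qM(y)$.
\end{proof}

We use the lemma in two forms. In the first, the decoder $Z$ is independent of
$q$. The second is transposed.

\begin{corollary}\label{cor:access}
In the setting of Lemma~\ref{lem:access} the following hold.
\begin{enumerate}
\item[(i)] For each $q$ there are matrices $U_q,V_q$, where $V_q$ has at most
$2(m+1)|Y|/r$ rows, such that
\[
a_q\otimes I_Y=Z\Pi_qX+U_qV_q .
\]
\item[(ii)] Let $\Omega$ be the disjoint union of $Y\times\{0,1\}^\ell$ and
$[m]\times Y$, and let
$\Omega_q=(H_q\times\{0,1\}^\ell)\cup([m]\times B_q)$. Then $|\Omega|=(m+r)|Y|$
and $|\Omega_q|\le(1+2m/r)|Y|$. There are column vectors $f_\omega$, independent
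of $q$, and row vectors $d_{q,\omega}$ such that
\[
a_q^\top\otimes I_Y=\sum_{\omega\in\Omega_q}f_\omega\,d_{q,\omega}
\qquad\text{for all }q.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\bar P_q=I_Y-P_q$, a coordinate projection of rank $|B_q|$.

(i) Put $E=a_q\otimes I_Y-Z\Pi_qX$. By (b), $P_qE(I_m\otimes P_q)=0$. So
$E=\bar P_qE+P_qE(I_m\otimes\bar P_q)$. The first term has at most $|B_q|$
nonzero rows, and the second has at most $m|B_q|$ nonzero columns.

(ii) By (b),
\[
a_q\otimes I_Y=P_qZ\,\Pi_qX-P_qZ\Pi_qX\,(I_m\otimes\bar P_q)+a_q\otimes\bar P_q .
\]
Let $W$ be the matrix $X$ stacked on $I_{[m]\times Y}$, with rows indexed by
$\Omega$. The right side is a matrix times $W[\Omega_q]$. Transpose this
equation, and let $f_\omega$ be the transpose of row $\omega$ of $W$.
\end{proof}

\subsection{Halving the Number of Accesses}

We build the scheme through a sequence of more structured objects. Fix
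$\lambda$. With $n$ copies, a \emph{cell} is a row vector in $\Z^{\lambda n}$,
that is, a linear form in the data that we may store.

\begin{definition}[Layout]
A \emph{layout} with $n$ copies and parameters $(R,A,J,\Lambda)$ consists of a
set of at most $Rn$ \emph{channels} and a set of \emph{spare cells}. Each channel
$\kappa$ has a column vector $g_\kappa\in\Z^n$ and a list of at most $\Lambda$
cells. None of this depends on $v$. For every $v\in\{0,1\}^\lambda$ we require
\begin{equation}\label{eq:layout}
v^\top\otimes I_n=\sum_{(\kappa,c)\in\cA_v}g_\kappa\,c+E_v .
\end{equation}
Here $\cA_v$ is a multiset of at most $An$ \emph{active pairs} $(\kappa,c)$ with
$c$ in the list of $\kappa$. The matrix $E_v$ is a matrix times a stack of at
most $Jn$ spare cells.
\end{definition}

Active cells in the same channel can be added together before decoding. This is
why we keep track of the number of channels.

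\begin{lemma}\label{lem:halve}
Let $h\ge2$ be an integer and $r\ge4h$ a power of two. A layout with $n$ copies
and parameters $(R,A,J,\Lambda)$ can be turned into one with $n'$ copies, where
$rn\le n'\le n\cdot2^{(h\log(\Lambda r))^{O(1)}}$, and with parameters
\[
R'=\Big(1+\frac2h\Big)R,\qquad A'=\frac A2+5hR,\qquad
J'=J+\frac{2(\Lambda+1)(A+R)}r,\qquad\Lambda'=5h^2r .
\]
\end{lemma}

\begin{proof}
We tensor \eqref{eq:layout} with two identity matrices, $I_Y$ and $I_{Y'}$, so
that $n'=n|Y||Y'|$. Each old spare cell $c$ is replaced by the rows of
$c\otimes I_Y\otimes I_{Y'}$. The old matrix $E_v$ then uses at most $Jn'$ spare
cells.

\emph{Step 1: lookup.} Pad every list to length $\Lambda$ with zero cells, and
let $C_\kappa$ be the matrix whose rows are the list of $\kappa$. Put $k=10h$.
Let $a_1,\dots,a_Q$ be all nonnegative vectors in $\Z^\Lambda$ with sum at most
$k$, so $Q\le(\Lambda+1)^k$. Cut the active pairs of each channel into bundles of
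size $k$, with at most one smaller bundle per channel. There are at most
$(A/k+R)n$ bundles. A bundle in channel $\kappa$ contributes
$g_\kappa a_qC_\kappa$ to \eqref{eq:layout}, for some $q$.

\emph{Step 2: compression.} Apply Corollary~\ref{cor:access}(i) to
$a_1,\dots,a_Q$ with parameter $r$. This defines $Y$. For
$j\in Y\times\{0,1\}^\ell$, let $Z_j$ be column $j$ of $Z$, and let
$c_{\kappa,j}$ be row $j$ of $X(C_\kappa\otimes I_Y)$. Then
\begin{equation}\label{eq:step2}
(g_\kappa a_qC_\kappa)\otimes I_Y
=\sum_{j\in H_q\times\{0,1\}^\ell}(g_\kappa\otimes Z_j)\,c_{\kappa,j}
+(g_\kappa\otimes I_Y)\,U_q\cdot V_q(C_\kappa\otimes I_Y).
\end{equation}
The sum has exactly $|Y|$ terms. For all $q$ and $\kappa$, we make the rows of
$(V_q(C_\kappa\otimes I_Y))\otimes I_{Y'}$ spare cells. Each bundle uses at most
$2(\Lambda+1)|Y||Y'|/r$ of them, which gives the bound $J'$.

\emph{Step 3: transposed compression.} The sum in \eqref{eq:step2} draws on
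$r|Y|$ different column vectors for each old channel, which is too many. Let $r'$
be the largest power of two that is at most $|Y|/h$. As $|Y|\ge r\ge4h$, we have
$r'\ge4$. Apply Corollary~\ref{cor:access}(ii) to the $r|Y|$ vectors $Z_j^\top$,
with $m=|Y|$ and parameter $r'$. This defines $Y'$, and sets
$\Omega_j\subseteq\Omega$ with
\[
|\Omega|\le(1+1/h)|Y||Y'|,\qquad|\Omega_j|\le(1+4h)|Y'|\le5h|Y'| .
\]
Each term of the sum in \eqref{eq:step2} now satisfies
\[
\big((g_\kappa\otimes Z_j)\,c_{\kappa,j}\big)\otimes I_{Y'}
=\sum_{\omega\in\Omega_j}(g_\kappa\otimes f_\omega)\cdot
d_{j,\omega}\,(c_{\kappa,j}\otimes I_{Y'}).
\]
The new channels are the pairs $(\kappa,\omega)$, with column vectors
$g_\kappa\otimes f_\omega$. The list of $(\kappa,\omega)$ contains the cell
$d_{j,\omega}(c_{\kappa,j}\otimes I_{Y'})$ for each $j$ with $\omega\in\Omega_j$.
These objects do not depend on $v$. Each bundle yields at most $5h|Y||Y'|$ active
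pairs. So we may take $A'=5h(A/k+R)=A/2+5hR$.

For a fixed $\kappa$, the new lists have total length at most $5hr|Y||Y'|$. Cut
each list into pieces of length $5h^2r$, with at most one shorter piece, and make
each piece a channel with the same column vector. This adds at most $|Y||Y'|/h$
channels for each $\kappa$, which gives $R'$ and $\Lambda'$.

Finally, Lemma~\ref{lem:access} gives
$\log|Y|\le(k\log(\Lambda+1)\log r)^{O(1)}$ and
$\log|Y'|\le(\log(r|Y|))^{O(1)}$.
\end{proof}

The number of copies grows quickly, but $\Lambda'$ does not depend on it. This is
what allows the lemma to be iterated.

\subsection{Proof of Theorem~\ref{thm:scheme}}

\paragraph{Iteration.}
Start with one copy and one channel, with $g=1$, whose list consists of the
$\lambda$ unit vectors. This is a layout with parameters
$(1,\lambda,0,\lambda)$. Let $h=\lceil\log\lambda\rceil+1$. Apply
Lemma~\ref{lem:halve} $h$ times. Each time, let $r$ be the least power of two
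with
\[
r\ge8h(\lambda+88h)(\Lambda+1)/\eta ,
\]
where $\Lambda$ is the current list length.

Throughout, $R\le(1+2/h)^h<8$. After $i$ steps, $A\le\lambda/2^i+80h$. So
$A+R\le\lambda+88h$, and each step increases $J$ by at most $\eta/(4h)$. Each
step multiplies $\Lambda$ by $(\lambda/\eta)^{O(1)}$, so $\log\Lambda=O(L^2)$
throughout. We arrive at a layout with
\[
16/\eta\le n\le2^{L^{O(1)}},\qquad R\le8,\qquad A\le81h,\qquad J\le\eta/4,
\qquad\Lambda\le2^{O(L^2)} .
\]

\paragraph{Balancing the channels.}
It remains to reduce the cost from $O(hn)$ to $(1+\eta)n$. Take as indices $q$
all pairs $(\kappa,i)$, where $\kappa$ is a channel and $i\in[81hn]$, and put
$a_q=g_\kappa^\top$. For each $v$, assign the active pairs to \emph{distinct}
indices $q$, each to an index with its own channel. Let $r$ be the largest power
of two that is at most $\eta n/4$, and apply Corollary~\ref{cor:access}(ii) with
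$m=n$. An active pair $(\kappa,c)$ assigned to $q$ contributes
\[
(g_\kappa c)\otimes I_Y=\sum_{\omega\in\Omega_q}f_\omega\cdot
d_{q,\omega}(c\otimes I_Y).
\]
We now have $n^*=n|Y|$ copies and $|\Omega|\le(1+\eta/4)n^*$ channels $\omega$.
The list of $\omega$ contains $d_{q,\omega}(c\otimes I_Y)$ for all $q=(\kappa,i)$
with $\omega\in\Omega_q$ and all $c$ in the list of $\kappa$. Its length is at
most $\Lambda^*=2^{L^{O(1)}}$.

Fix $v$, and let $z_\omega$ be the number of assigned indices $q$ with
$\omega\in\Omega_q$. This is the number of active pairs in channel $\omega$. A
channel has the form $(y,l)$ or $(i,y)$ with $y\in Y$. Fix its other component
and choose $y$ uniformly. By Lemma~\ref{lem:access}(a), $z_\omega$ is then a sum
of at most $81hn$ pairwise independent indicators, each with mean at most
$2/r\le16/(\eta n)$. Its mean $\bar z$ and its variance are therefore at most
$\mu=\lceil1296h/\eta\rceil$.

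\paragraph{The final table.}
The matrix $C$ consists of the spare cells (tensored with $I_Y$) and, for each
channel, all sums of at most $2\mu$ cells of its list, with repetitions allowed.
Its size is $2^{L^{O(1)}}(\Lambda^*+1)^{2\mu}=2^{L^{O(1)}/\eta}$. Channel
$\omega$ needs $\lceil z_\omega/2\mu\rceil$ rows of $C$, and
\[
\lceil z_\omega/2\mu\rceil\le1+(z_\omega-\bar z)^2/\mu^2 .
\]
This is clear for $z_\omega\le2\mu$. For $z_\omega>2\mu$ it follows from
$z_\omega/2\mu\le(z_\omega-\mu)/\mu\le(z_\omega-\mu)^2/\mu^2$. Averaging over
$y$, a channel needs at most $1+1/\mu\le1+\eta/4$ rows. The cost is thus at most
\[
\big((1+\eta/4)^2+\eta/4\big)n^*\le(1+\eta)n^* .
\]

\paragraph{Running time.}
Every step above is an explicit formula. Apart from the final table of sums, all
sets and matrices have size $2^{L^{O(1)}}$. In each use of
Lemma~\ref{lem:halve}, the new entries are linear in the old ones, with
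coefficients of $L^{O(1)}$ bits. The last two steps are performed only once.
Hence all entries have $L^{O(1)}$ bits. We compute $(J_v,D_v)$ by following
$\cA_v$ and $E_v$ through the construction. A sum in the final table is addressed
by its channel and a tuple of $2\mu$ list positions, so this computation need not
scan the table. \qed

\subsection{From Schemes to Polynomials}

The matrix $D_v$ is dense, so applying it takes about $n^2$ operations. In a
tensor power of the scheme this overhead is paid only once.

\begin{lemma}\label{lem:tensor}
Let $\lambda,\eta,L,n$ be as in Theorem~\ref{thm:scheme}, and let $N\ge n^t$.
Tensors $T_1,\dots,T_N\in(\Z^\lambda)^{\otimes t}$ with $B$-bit entries can be
preprocessed in time $N2^{tL^{O(1)}/\eta}\poly(B)$ so that, given
$v_1,\dots,v_t\in\{0,1\}^\lambda$, all the values
$\langle T_j,v_1\otimes\dots\otimes v_t\rangle$ are computed in time
$N(1+\eta)^t\,2^{L^{O(1)}}\poly(t,B)$.
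\end{lemma}

\begin{proof}
Split the tensors into at most $2N/n^t$ batches of size $n^t$, padding with
zeros. Index a batch by $[n]^t$, so that it is a single tensor
$T\in(\Z^{\lambda n})^{\otimes t}$. Store $C^{\otimes t}T$. The required values
are
\[
\Big(\bigotimes_{i=1}^t(v_i^\top\otimes I_n)\Big)T
=\Big(\bigotimes_{i=1}^tD_{v_i}\Big)\,
(C^{\otimes t}T)[J_{v_1}\times\dots\times J_{v_t}] .
\]
We read at most $\tau^t$ entries, where $\tau=(1+\eta)n$. We then apply the
matrices $D_{v_i}$ one axis at a time, as in Yates's algorithm. Each intermediate
array has at most $\tau^t$ entries, and each entry costs $O(\tau)$ operations. A
batch therefore takes $O(t\tau^{t+1})$ operations on integers of $B+tL^{O(1)}$
bits. The stored tensor is computed one axis at a time in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $g=\lceil(16/\eta)^2\rceil$ and $p=\lceil t/g\rceil$. Split the variables
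into $p$ blocks of size at most $\lceil d/p\rceil$. Let $x^{(i)}$ be block $i$ of
$x$ together with an extra coordinate equal to $1$, padded with zeros to length
$\lambda=\lceil d/p\rceil+1\le dg/t+2$.

Every monomial of degree at most $t$ is a coordinate of
$\bigotimes_{i=1}^p(x^{(i)})^{\otimes t_i}$ for some \emph{type}
$(t_1,\dots,t_p)$ with $\sum_it_i=t$. Assign each monomial to one such
coordinate. Each $F_j(x)$ is then a sum, over the types, of the inner product of
a fixed tensor with a tensor product of $t$ Boolean vectors of length $\lambda$.
Since $g\ge256$, we have $\log(e(g+1))\le\sqrt g$. The number of types is
therefore at most
\[
\binom{t+p}{p}\le(e(g+1))^{p}\le2^{\eta t/16}\cdot e(g+1).
\]
Apply Lemma~\ref{lem:tensor} to each type, with parameter $\eta/2$. We have
$\log(8\lambda/\eta)=O(L)$, so $N\ge2^{tL^K}\ge n^t$ for large $K$. The time
bounds follow from $(1+\eta/2)^t\le2^{3\eta t/4}$ and $g\le2^{O(L)}$.
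\end{proof}

\section{Data Structures for High-Dimensional Search}\label{sec:apps}

Each of our three problems has the following form. A query makes some database
points \emph{close} and some \emph{far}, and we can test in time $\poly(d)$
whether a given point is far. If a close point exists, we must return a point
that is not far. We first give one general reduction, and then supply a
polynomial for each problem.

\subsection{Searching with Polynomial Filters}

\begin{definition}[Filter]
Let $u,k,w$ be positive integers with $k\le w$, and let $s=2^u$. Split the
database into $\lceil N/s\rceil$ groups of at most $s$ points. A
\emph{$(u,k,w)$-filter with success probability $p$} is a random choice of
\begin{itemize}
\item a map from queries $x$ to vectors $x'\in\{0,1\}^{wu}$, and
\item for each group $G$, an integer polynomial $F_G(x')$ of degree at most $ku$,
together with a test on its value.
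\end{itemize}
For each query, a group that contains a close point must pass its test with
probability at least $p$. A group that consists of far points must pass with
probability at most $1/s$. The map and the tests must be computable in time
$\poly(d,w)$. Each $F_G$ must be sampled, and evaluated at a Boolean point, in
time $s\cdot\poly(d,w)$, and its values must have $\poly(d,w)$ bits.
\end{definition}

\begin{lemma}\label{lem:filter}
Let $0<\delta\le1$ and $L=\log(16w)$, and suppose that
\begin{equation}\label{eq:range}
4L^K\le u\le\frac{\delta\log N}{8k^2L^K}.
\end{equation}
A $(u,k,w)$-filter with success probability $p$ gives a data structure with
preprocessing time $N^{1+\delta}\poly(d,w)$ and worst-case query time
$N2^{-u/2}\poly(d,w)$. It never returns a far point. If a close point exists, it
returns a point with probability at least $p-2^{-u/2}$.
\end{lemma}

\begin{proof}
Let $t=ku$ and $N'=\lceil N/s\rceil$. By \eqref{eq:range}, $s\le N^{1/8}$ and
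$tL^K\le\frac18\log N$. There are at most $(ew/k)^t\le2^{tL}$ Boolean points of
weight at most $t$. Evaluate each $F_G$ on these points, and obtain its
multilinear coefficients by inclusion-exclusion. This takes time
$N2^{2tL}\poly(d,w)\le N^{1+\delta}\poly(d,w)$.

Apply Theorem~\ref{thm:poly} to these $N'$ polynomials in $wu$ variables, with
$\eta=1/(4k)$. The parameter $L$ of that theorem equals $\log(16w)$, and
$N'\ge N^{7/8}\ge2^{tL^K}$. Since $tL^K/\eta=4k^2uL^K\le\frac\delta2\log N$, the
preprocessing time is as claimed. Since $\eta t+L^K\le u/2$, all the values
$F_G(x')$ are computed in time $N2^{-u/2}\poly(d,w)$.

Scan the groups that pass, and return the first point that is not far. Give up
after $\lfloor N'/\sqrt s\rfloor+1$ groups. This also takes time
$N2^{-u/2}\poly(d)$. The expected number of passing groups that consist of far
points is at most $N'/s$. By Markov's inequality, it exceeds $N'/\sqrt s$ with
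probability at most $1/\sqrt s$. If it does not, and a group with a close point
passes, then the scan succeeds.
\end{proof}

Suppose that there are $2^{O(d)}$ possible queries and that $p\ge1/2$. Then, with
probability $1-1/N$, a collection of $O(d)$ independent copies answers
\emph{every} query correctly. The next two corollaries are meant in this sense,
so they also hold for adaptively chosen queries.

\subsection{Partial Match}

\begin{corollary}\label{cor:pm}
Fix $0<\delta\le1$. Partial match on $N$ strings of length $d=c\log N$, for any
$c\ge1$, has a data structure with preprocessing time $N^{1+\delta}\poly(d)$ and
query time $N^{1-\gamma}\poly(d)$, where
\[
\gamma=\Omega\big(\delta/\log^{O(1)}(2c/\delta)\big).
\]
\end{corollary}

\begin{proof}
Call the matching strings close and all others far. Encode a string $y$ as
$y'=(y,1-y)\in\{0,1\}^{2d}$. Encode a pattern as $x'\in\{0,1\}^{2d}$ by marking
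coordinate $i$ if its $i$th symbol is $0$, and coordinate $d+i$ if that symbol is
$1$. Then $y$ matches if and only if $\langle x',y'\rangle=0$.

Let $k=2$ and $w=\lceil C_0(c/\delta)^2\rceil$ for a large constant $C_0$. Let
$L=\log(16w)$ and $u=\lfloor\delta\log N/(32L^K)\rfloor$. We claim the bound for
$\gamma=\delta/(160L^{2K})$. If $u<4L^K$, then $N^\gamma\le2$, and a linear scan
suffices. Otherwise \eqref{eq:range} holds and $u\ge\delta\log N/(64L^K)$. For
large $C_0$ we have $C_0c/\delta\ge128L^K$, so $wu\ge2d$. Pad $x'$ with zeros to
length $wu$.

With independent uniform bits $b_y$ and $r_{j,i}$, put
\[
F_G(x')=\sum_{y\in G}b_y\prod_{j=1}^{2u}
\Big(1-\sum_{i=1}^{2d}r_{j,i}\,x'_iy'_i\Big).
\]
The group passes if this value is odd. For a matching $y$ the product is $1$, so
its group passes with probability $1/2$. For any other $y$ the product is odd
with probability $4^{-u}$. So a group without a match passes with probability at
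most $s4^{-u}=1/s$. Lemma~\ref{lem:filter} applies, and $2^{-u/2}\le N^{-\gamma}$.
\end{proof}

\subsection{Approximate Near Neighbors}

We use the probabilistic polynomial for threshold functions of Alman and
Williams~\cite{AW15}. For every $m$, every threshold $\theta$ and every
$0<\sigma<1/2$, there is a random integer polynomial of degree
$O(\sqrt{m\log(1/\sigma)})$ that, for each $z\in\{0,1\}^m$, equals the indicator
of $\sum_iz_i\le\theta$ with probability at least $1-\sigma$. It is defined by a
recursion on subsamples of $m/10$ variables, and can be sampled, and evaluated at
Boolean points, in time $\poly(m)$. Following~\cite{ACW16}, we multiply it by a
Chebyshev polynomial.

\begin{lemma}\label{lem:annfilter}
Let $\eps=\beta^3$, where $1/\beta$ is a positive integer, and let $1\le R\le d$
be an integer. Call $y\in\{0,1\}^d$ close if its distance from the query is at
most $R$, and far if the distance exceeds $(1+\eps)R$. There are
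$k=O(\eps^{-1/3})$ and $w=O(\eps^{-2})$ such that, for every $1\le u\le\log N$,
there is a $(u,k,w)$-filter with success probability $3/4$.
\end{lemma}

\begin{proof}
Let $C_0$ be a large integer constant, $w=C_0/\eps^2$ and $m=wu$. As
in~\cite{KOR00}, let each of the $m$ bits of $x'$ be the parity of $x$ on an
independent random set, which contains each coordinate with probability $1/(4R)$.
Define $y'$ with the same sets. If $x$ and $y$ have distance $\Delta$, then the
bits of $z=x'\oplus y'$ are independent, with mean
\[
\pi(\Delta)=\tfrac12\Big(1-\big(1-\tfrac1{2R}\big)^\Delta\Big).
\]
Write $\pi_0=\pi(R)$. A close point has $\pi(\Delta)\le\pi_0$. A far point has
\[
\pi(\Delta)\ge\pi_0+\tfrac12\cdot\tfrac12\,(1-e^{-\eps/2})\ge\pi_0+\eps/16 .
\]

Let $\bar z$ be the average of all bits of $z$, and $\hat z$ the average of the
first $C_0u/\beta^2$ bits. Let $Q(z)$ be the Alman--Williams polynomial for the
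event $\hat z\le\pi_0+\beta$, with error $4^{-u}/3$. Its degree is $O(u/\beta)$.
Call $y$ \emph{typical} if
\[
|\bar z-\pi(\Delta)|\le\eps/64,\qquad|\hat z-\pi(\Delta)|\le\beta,
\qquad\text{and }Q(z)\text{ is correct.}
\]
By Hoeffding's inequality, each point is typical with probability at least
$1-4^{-u}$ when $C_0$ is large.

Put $a=\pi_0+3\eps/64$ and $j=10u/\beta$. With $T_j$ the Chebyshev polynomial of
degree $j$, define
\[
f_y(x')=\big(Q(z)\,T_j(\xi)\big)^2,\qquad
\text{where }\xi=1+\frac{2(a-\bar z)}{3\beta}.
\]
Each bit of $z$ is affine in $x'$, so $f_y$ has degree $O(u/\beta)$. It is
nonnegative everywhere.

Let $y$ be far and typical. If $Q(z)=0$, then $f_y=0$. If $Q(z)=1$, then
$\pi(\Delta)\le\pi_0+2\beta$, and hence $a\le\bar z\le\pi_0+3\beta\le a+3\beta$.
So $\xi\in[-1,1]$ and $f_y\le1$.

Let $y$ be close and typical. Then $Q(z)=1$ and $a-\bar z\ge\eps/32$, so
$\xi\ge1+\beta^2/48$. Since $T_j(1+\zeta)\ge\frac12(1+\sqrt{2\zeta})^j$ for
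$\zeta\ge0$, we get
\[
T_j(\xi)\ge\tfrac12(1+\beta/5)^j\ge2^{j\beta/5-1}\ge2^u .
\]
Hence $f_y\ge4^u>s$.

A group passes if $\sum_{y\in G}f_y>s$. Multiplying this sum by a common
denominator, which has $\poly(d,w)$ bits, gives the integer polynomial $F_G$. A
group with a close point passes with probability at least $1-4^{-u}\ge3/4$. A
group of far points passes only if one of them is not typical, which has
probability at most $s4^{-u}=1/s$. Finally, we may enlarge $C_0$ so that
$k\le w$, because $k=O(\sqrt{C_0}/\beta)$.
\end{proof}

\begin{corollary}\label{cor:ann}
Fix $0<\eps,\delta\le1$. The $(1+\eps)$-approximate near neighbor problem on $N$
points of $\{0,1\}^d$ has a data structure with preprocessing time
$N^{1+\delta}\poly(d)$ and query time $N^{1-\gamma}\poly(d)$, where
\[
\gamma=\Omega\big(\delta\,\eps^{2/3}/\log^{O(1)}(2/\eps)\big).
\]
\end{corollary}

\begin{proof}
We may assume that $R$ is an integer with $1\le R\le d$, as the other cases
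reduce to this one or to exact search. Decrease $\eps$ by a factor of at most $8$
so that Lemma~\ref{lem:annfilter} applies. Then $k^2=O(\eps^{-2/3})$ and
$L=O(\log(2/\eps))$. Use Lemma~\ref{lem:filter} with the largest $u$ allowed by
\eqref{eq:range}. Such a $u$ exists for all large $N$.
\end{proof}

\subsection{Random Instances}

Let the database consist of $N$ independent uniform points of $\{\pm1\}^d$, where
$d\ge16\rho^{-2}\ln N$. The query is obtained from one \emph{planted} database
point by flipping each coordinate independently with probability $(1-\rho)/2$.

\begin{corollary}\label{cor:random}
Fix $0<\rho,\delta\le1$. After preprocessing in time $N^{1+\delta}\poly(d)$, the
planted point can be found with probability $1-o(1)$ in time
$N^{1-\gamma}\poly(d)$, where
\[
\gamma=\Omega\big(\delta/\log^{O(1)}(2/\rho)\big).
\]
\end{corollary}

\begin{proof}
Call the planted point close and all others far. By Hoeffding's inequality, with
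probability $1-O(1/N)$ the test $\langle x,y\rangle\ge\rho d/2$ accepts exactly
the planted point. We use the proof of Lemma~\ref{lem:filter}, with probabilities
taken over the input.

Let $k=2$ and $w=\lceil32/\rho^2\rceil$. Let $u$ be the largest value allowed by
\eqref{eq:range}. Then $m=wu\le d$. Let $x'$ encode the first $m$ coordinates of
$x$, and put $S_y=\sum_{i\le m}x_iy_i$. Define $F_G=\sum_{y\in G}S_y^{2u}$. The
group passes if $F_G\ge(\rho m/2)^{2u}$.

For the planted point, $S_y\ge\rho m/2$ except with probability
$e^{-\rho^2m/8}\le e^{-4u}$. For any other point, $S_y$ is a sum of $m$
independent signs, so $\mathbb E\,S_y^{2u}\le(2um)^u$. The threshold is at least
$(8um)^u$, because $\rho^2m\ge32u$. By Markov's inequality, a group without the
planted point passes with probability at most $s4^{-u}=1/s$.
\end{proof}

\section{Open Problems}\label{sec:open}

\paragraph{Matching the Offline Exponent for Near Neighbors.}
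We obtain $\eps^{2/3}$, where the offline algorithm has $\eps^{1/3}$. The loss
comes from the final table in Theorem~\ref{thm:scheme}, whose size is exponential
in $1/\eta$. A scheme of size $2^{\polylog(\lambda/\eta)}$ would replace $k^2$ by
$k$ in \eqref{eq:range}, and so would close the gap up to logarithmic factors.
Does such a scheme exist?

\paragraph{The Number of Copies.}
We have not tried to optimize the constant $K$. Can the number of copies and the
size of a scheme both be polynomial in $\lambda$ for constant $\eta$? This would
give partial match data structures with the offline exponent $1/O(\log c)$.

\paragraph{Practical Bounds.}
Our data structures improve on hashing only for very small $\eps$ and very large
$N$. It would be interesting to know the largest approximation factor for which
hashing is not optimal.

\end{document}
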